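\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Rem}{\operatorname{Rem}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\maxcut}{\textsc{Max-Cut}\xspace}
\newcommand{\maxbis}{\textsc{Max-Bisection}\xspace}
\newcommand{\maxkcut}{\textsc{Max}-$k$-\textsc{Cut}\xspace}
\newcommand{\maxksec}{\textsc{Max}-$k$-\textsc{Section}\xspace}

\title{Matching the Frieze--Jerrum Ratio for the Max-$k$-Section Problem\\ for All Large $k$}
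\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \maxksec one must split the vertices of a weighted graph into $k$ parts of the same size so as to cut as much weight as possible. Dropping the size constraints gives \maxkcut, for which Frieze and Jerrum's algorithm has the best known guarantee. We show that, for all but finitely many $k$, this guarantee survives the size constraints with no loss: for every $k\ge k_0$ and every $\delta>0$, \maxksec has a polynomial time $(\alpha_k-\delta)$-approximation, where $\alpha_k$ is the exact Frieze--Jerrum constant. Any ratio above $\alpha_k$ would improve on their algorithm for \maxkcut. This contrasts with $k=2$, where the relaxation we use is known to fall short of the Goemans--Williamson constant. The rounding runs correlated exponential clocks, and its analysis does not use a computer.
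\end{abstract}

\section{Introduction}

An instance of \maxksec is an undirected graph $G=(V,E)$ with non-negative edge weights, whose number of vertices $n$ is divisible by $k$. A solution is a partition of $V$ into $k$ parts of size $n/k$, and its value is the weight of the edges whose endpoints lie in different parts. \maxkcut has the same objective and allows parts of any size.

For $k=2$ the unconstrained problem is \maxcut, which Goemans and Williamson \cite{GW95} approximate within $\alpha_{\rm GW}\approx0.87856$. Frieze and Jerrum \cite{FJ97} extended their method to every $k$. Their relaxation gives each vertex a unit vector, with inner products at least $-1/(k-1)$, and each vertex picks the one of $k$ random Gaussian vectors with which it has the largest inner product. Let $(Z_i,Z_i')$, $i=1,\dots,k$, be independent pairs of standard Gaussians with correlation $-1/(k-1)$, and put
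\[
\alpha_k\triangleq\Pr\big[\arg\max_i Z_i\ne\arg\max_i Z_i'\big]=1-\frac1k+(2+o(1))\frac{\ln k}{k^2}.
\]
An edge that the relaxation cuts completely is cut with probability exactly $\alpha_k$, so the Frieze--Jerrum guarantee is at most $\alpha_k$. For example, $\alpha_3\approx0.836$ is the guarantee for $k=3$ \cite{GW04,dKPW04}.

\maxksec is at least as hard to approximate as \maxkcut. Indeed, $k$ disjoint copies of a graph can be split evenly by using a different cyclic shift of one $k$-cut in each copy. The basic question is whether the size constraints make the problem any harder.

For $k=2$, that is, for \maxbis, Raghavendra and Tan \cite{RT12} obtained $0.85$ by rounding a globally uncorrelated solution of a semi-definite program. Austrin, Benabbas, and Georgiou \cite{ABG16} raised this to $0.8776$ and conjectured that $\alpha_{\rm GW}$ can be approached. Recently, Brakensiek, Huang, Potechin, and Zwick \cite{BHPZ25} showed that such solutions have an integrality ratio below $0.87853<\alpha_{\rm GW}$. Within this framework, then, balance has a price when $k=2$.

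For $k=3$, Katzelnick, Pillai, Schwartz, and Singh \cite{KPSS23} set out to narrow the gap between the two problems and obtained $0.795$. Their algorithm extends to larger $k$, but its edge-by-edge ratio cannot exceed about $0.8192$, which a random partition beats once $k\ge6$. For general $k$, Andersson \cite{And99} obtained $1-1/k+\Theta(1/k^3)$. To our knowledge, the \maxkcut ratio has not been matched for any value of $k$.

\subsection{Our Results and Techniques}

We close the gap for all but finitely many $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $k_0$ such that, for every fixed $k\ge k_0$ and $\delta>0$, a randomized polynomial time algorithm for \maxksec returns a solution of expected value at least $(\alpha_k-\delta)\OPT$.
\end{theorem}

Here $k_0$ does not depend on $\delta$, so the theorem matches the constant $\alpha_k$ itself and not only its asymptotic expansion. By the reduction above, a better ratio would beat the Frieze--Jerrum algorithm on \maxkcut. Isaksson and Mossel \cite{IM12} showed that doing so is Unique-Games-hard if the Standard Simplex Conjecture holds for negative correlations. Under that conjecture, Theorem~\ref{thm:main} is optimal and the two problems have the same approximation threshold. We do not compute $k_0$, and the theorem does not settle small cases such as $k=3$.

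We start, as in \cite{RT12}, from a globally uncorrelated solution in which vertex $u$ has a marginal distribution $x_u$ over the parts. Following the linear biases of \cite{ABG16}, we place $u$ in part $i$ with probability $(1-\kappa)/k+\kappa x_u^i$, for a suitable $\kappa\approx\sqrt{2\ln k/k}$. Since this is affine in $x_u$, the parts have the right expected sizes. When all marginals are uniform, our algorithm is that of Frieze and Jerrum. The analysis therefore has no slack at the uniform point, and must show that every departure from it is harmless. Three ingredients make this possible.

The first is the use of \emph{exponential clocks} \cite{GHYZ11,BNS13}, which realize any prescribed marginals exactly. We drive the $k$ clocks by $k$ independent Gaussian projections. This bounds the probability that an edge is not cut by a sum with one term per part.

The second is the choice of the vectors that are projected. A part that $u$ favors is more sensitive to its Gaussian. If all parts project the same vector, as in \cite{FJ97}, the extra sensitivity is wasted when the two endpoints of an edge favor different parts. We give each part a shared block and a block of its own, and let the latter absorb exactly the first-order change in sensitivity. What remains is a second-order gain for \emph{every} pair of marginals; see~\eqref{eq:gain}.

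The third deals with marginals that are very close to uniform, where this gain tends to zero and no fixed error term can be afforded. We show that the error varies very little and has dimension-free bounds on its high derivatives. Interpolating between these facts bounds its second derivative.

\subsection{Additional Related Work}

Before \cite{KPSS23}, the best ratio for $k=3$ was $0.6733$, due to Ling \cite{Ling09}. De Klerk, Pasechnik, and Warners \cite{dKPW04} sharpened the analysis of \cite{FJ97} for small $k$. Khot, Kindler, Mossel, and O'Donnell \cite{KKMO07} proved that \maxkcut is Unique-Games-hard to approximate beyond $1-1/k+(2+o(1))\ln k/k^2$. Thus the asymptotics of Theorem~\ref{thm:main} are optimal without the Standard Simplex Conjecture. Two recent preprints give sharp hardness for \textsc{Max-$3$-Cut} \cite{Hei26} and a proof of the Unique Games Conjecture \cite{OAI26}. Our proof uses none of these results.

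\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:sdp} gives the relaxation. Section~\ref{sec:alg} describes the algorithm and reduces Theorem~\ref{thm:main} to one inequality, which is proved in Section~\ref{sec:ineq}. The appendices contain the proofs of the analytic lemmas.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is sufficiently large, $L\triangleq\ln k$, and $\sigma\triangleq1/(k-1)$. Asymptotic notation refers to $k\to\infty$ and is uniform in all other quantities; $\tO$ hides a fixed power of $L$. For a quantity indexed by $i\in[k]$ we write $\avg$ for its average over $i$. The standard Gaussian density and distribution function are $\phi$ and $\Phi$, and $\phi_\rho$ is the standard bivariate Gaussian density with correlation $\rho$.

For $0<p\le1$, let $M_p$ have distribution function $\Phi^{1/p}$. When $1/p$ is an integer, this is the maximum of $1/p$ independent Gaussians. Define
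\[
m(p)\triangleq\EE[M_p]\ge0,\qquad h(p)\triangleq p\,m(p),\qquad t\triangleq m(1/k).
\]
The function $m$ is decreasing. The classical estimate for the expected maximum \cite[\S28.6]{Cra46} gives
\begin{equation}\label{eq:max}
m(p)^2=2\ln(1/p)-\ln\ln(1/p)+O(1)\qquad(p\to0).
\end{equation}
In particular $t^2=2L-\ln L+O(1)$. The density of $M_p$ is $\phi$ times a log-concave function, so $\EE[e^{\theta(M_p-m(p))}]\le e^{\theta^2/2}$ for all real $\theta$ \cite[Chapter~5]{BGL14}.

\begin{lemma}\label{lem:max}
Let $z(y)\triangleq\Phi^{-1}(\exp(-e^y))$. Every derivative of $z$ is bounded by a polynomial in $|z(y)|$. For $k^{-2}\le p\le1$, the $j$th derivative of $m(p)$ with respect to $\ln p$ is $O(1)$ for $j=1,2$, and is $\tO(1)$ for every fixed $j$.
\end{lemma}

For $F:\RR^k\to\RR^k$ let $\widehat F(\nu)\in\RR^k$, $\nu\in\mathbb N^k$, be its coefficients in the orthonormal Hermite basis, and let
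\[
\|F\|_*^2\triangleq\sum_\nu L^{-|\nu|}\|\widehat F(\nu)\|^2 .
\]
We use Gaussian hypercontractivity \cite[Chapter~11]{OD14}: if $Z,Z'$ are $\rho$-correlated Gaussian vectors with $0\le\rho\le1$, then $\EE[f(Z)g(Z')]\le\|f\|_{1+\rho}\|g\|_{1+\rho}$. Take $\rho=1/L$ and note that $\mu^{1/(1+1/L)}\le e^3(\mu+k^{-3})$ for $\mu\ge0$. For $F$ with values in $[-1,1]^k$ this gives
\begin{equation}\label{eq:hyper}
\|F\|_*^2=O\Big(\sum_{j=1}^k\big(\EE|F_j|+k^{-3}\big)^2\Big).
\end{equation}

\section{The SDP Relaxation for \maxksec}\label{sec:sdp}

Scale the edge weights $w_{uv}$ so that they sum to $1$. A random solution shows that $\OPT\ge1-1/k$. We use the relaxation of \cite{RT12,KPSS23}:
\begin{align*}
(\mathrm{SDP})\quad\text{maximize}\quad&\sum_{uv\in E}w_{uv}\Big(1-\sum_{i=1}^k\by_u^i\cdot\by_v^i\Big)\\
\text{s.t.}\quad&\|\by_\emptyset\|^2=1,\qquad \textstyle\sum_i\by_u^i=\by_\emptyset&&\forall u\in V\\
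&\by_u^i\cdot\by_u^j=0&&\forall u\in V,\ i\ne j\\
&\by_u^i\cdot\by_v^j\ge0&&\forall u,v\in V,\ \forall i,j\\
&\textstyle\sum_u\|\by_u^i\|^2=n/k&&\forall i.
\end{align*}
For two vertices $u,v$, the numbers $\by_u^i\cdot\by_v^j$ form a distribution on $[k]^2$ with marginals $x_u^i\triangleq\|\by_u^i\|^2$ and $x_v^j$. The centered vectors $\tilde\by_u^i\triangleq\by_u^i-x_u^i\by_\emptyset$ satisfy
\[
\tilde\by_u^i\cdot\tilde\by_v^i=\by_u^i\cdot\by_v^i-x_u^ix_v^i .
\]

\subsection{Globally Uncorrelated Solution}

Call a solution \emph{$\eta$-independent} if the mutual information of the above distribution, averaged over uniformly random $u,v\in V$, is at most $\eta$. Such solutions are obtained by conditioning in the Lasserre hierarchy.

\begin{lemma}[{Raghavendra and Tan \cite[Theorem~4.6]{RT12}}]\label{lem:RT}
For fixed $k$ and $\eta>0$, one can find in polynomial time a feasible $\eta$-independent solution to $\mathrm{SDP}$ of value at least $\OPT-\eta$.
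\end{lemma}

By Pinsker's and Jensen's inequalities, an $\eta$-independent solution satisfies
\begin{equation}\label{eq:pinsker}
\EE_{u,v}\Big[\sum_i|\tilde\by_u^i\cdot\tilde\by_v^i|\Big]\le\sqrt{2\eta}.
\end{equation}

\section{The Rounding Algorithm}\label{sec:alg}

\subsection{Correlated Exponential Clocks}

Let $p$ be a positive probability vector and $Z$ a standard Gaussian vector in $\RR^k$. The variables $T_i=-\ln\Phi(Z_i)$ are independent exponentials of mean $1$. Hence
\[
I_p(Z)\triangleq\arg\min_i T_i/p_i
\]
equals $i$ with probability $p_i$. For $\rho\in[-1,1]^k$, let $(Z_i,Z_i')$ be independent standard Gaussian pairs with correlations $\rho_i$. The \emph{collision probability} is
\[
\Col(p,q,\rho)\triangleq\Pr[I_p(Z)=I_q(Z')].
\]

\begin{lemma}\label{lem:mono}
$\Col$ is non-decreasing in each $\rho_i$. If $|\rho_i|\le0.8$ and $p_i,q_i\le1/2$, then $\partial\Col/\partial\rho_i=O((p_iq_i)^{0.55})$.
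\end{lemma}

\begin{lemma}\label{lem:product}
If $-1/5\le\rho_i\le0$ and $p_i,q_i\ge1/(2k)$ for all $i$, then
\[
\Col(p,q,\rho)\le\sum_ip_iq_i\exp\big(\rho_i\,m(p_i)m(q_i)+O(L\rho_i^2)\big).
\]
\end{lemma}

Let $f_p(Z)\in\{0,1\}^k$ be the indicator vector of $I_p(Z)$. Then
\begin{equation}\label{eq:hermite}
\Col(p,q,\rho)=\sum_\nu\rho^\nu\,\widehat f_p(\nu)\cdot\widehat f_q(\nu).
\end{equation}
The term $\nu=0$ is $p\cdot q$. Given $Z_i$, part $i$ wins with probability $\Phi(Z_i)^{1/p_i-1}$, and the other parts share the remaining probability in proportion to $p$. Thus $\EE[Z_if_p]=h(p_i)(\mathbf e_i-p)/(1-p_i)$, and the terms with $|\nu|=1$ sum to
\begin{equation}\label{eq:level1}
\sum_i\rho_i\,h(p_i)h(q_i)\left(1+\frac{p\cdot q-p_iq_i}{(1-p_i)(1-q_i)}\right).
\end{equation}

When $p$ and $q$ are uniform and all correlations equal $\rho$, write the collision probability as $c(\rho)=\sum_{d\ge0}W_d\rho^d$. Here $W_d\ge0$, $W_0=1/k$, $W_1=\sigma t^2$, and $c(-\sigma)=1-\alpha_k$. Define positive numbers $\kappa$ and $\kappa_0$ by
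\[
c(-\sigma)=\frac{1-\kappa^2}{k},\qquad\kappa_0^2=\sigma t^2 .
\]
The next lemma shows in particular that $\kappa$ is well defined and $\kappa^2=(2+o(1))L/k$.

\begin{lemma}\label{lem:weights}
We have $W_d=O(L^d/k)$ uniformly in $d$, and $W_2\le(\frac12+o(1))t^4/k$. Moreover, $(1-O(L/k))\kappa_0^2\le\kappa^2\le(1+2/k)\kappa_0^2$.
\end{lemma}

\subsection{The Algorithm}

The algorithm uses several functions of a scaled marginal $\xi=kx_u^i\in[0,k]$:
\[
\eps\triangleq\kappa(\xi-1),\qquad P\triangleq1+\eps,\qquad r\triangleq\frac{m(P/k)}{t},\qquad A\triangleq P\,r=\frac{h(P/k)}{h(1/k)}.
\]
The part will be chosen with probability $P/k\le2\kappa$. By \eqref{eq:level1}, $A$ measures its sensitivity to its Gaussian. Let $\dot A$ be the derivative of $A$ with respect to $\eps$ at $\eps=0$, and define
\[
\lambda\triangleq2\kappa\dot A\,\frac{k-1}{k-2},\qquad
\xi^\sharp\triangleq1+\frac{k-2}{k-1}(\xi-1),\qquad
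b\triangleq\begin{cases}\min\{\eps,1\}&\text{if }\xi\ge2,\\0&\text{otherwise.}\end{cases}
\]
The amplitudes $D$ of the part's own block and $S$ of the shared block are the positive numbers with
\[
D^2\triangleq\lambda\Big(1+\frac b{1000}\Big),\qquad S^2\triangleq A^2-D^2\xi^\sharp .
\]
We also write $\omega\triangleq S/A$. The choice of $\lambda$ gives $\lambda\xi^\sharp=\lambda+2\dot A\eps$, so $S^2$ has no term linear in $\eps$.

\begin{lemma}\label{lem:param}
We have $\dot A=1+o(1)$, and hence $\lambda=(2+o(1))\kappa$. For all $\xi\in[0,k]$:
\begin{enumerate}
\item $\frac12-O(\frac{\ln L}L)\le r^2\le1+o(1)$ and $|r-1|=O(|\eps|)$;
\item $S^2\ge1-\lambda+0.99\,r^2\eps^2$;
\item $0.49\le\omega^2\le1$ and $1-\omega^2\le5(\eps+2\kappa)/P^2$.
\end{enumerate}
\end{lemma}

For a vertex $u$ and a part $i$, evaluate these functions at $\xi=kx_u^i$ and form the direct sum
\begin{equation}\label{eq:vector}
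\frac{\sqrt{k\sigma}}{A}\Big(S\tilde\by_u^1\oplus\cdots\oplus S\tilde\by_u^k\ \oplus\ D\sqrt k\,\tilde\by_u^i\Big).
\end{equation}
The first $k$ summands form the shared block, of squared norm $\omega^2k\sigma(1-\|x_u\|^2)\le\omega^2$. The concave function $\sigma\xi(k-\xi)$ lies below its tangent at $\xi=1$, which is $\xi^\sharp$. So the last summand has squared norm $D^2\sigma\xi(k-\xi)/A^2\le1-\omega^2$. We can therefore complete \eqref{eq:vector} to a unit vector $\bz_u^i$ using a new coordinate that is private to $u$.

\begin{algorithm}[H]
\caption{\maxksec Rounding Algorithm}\label{alg:main}
\DontPrintSemicolon
\KwIn{a feasible solution to $\mathrm{SDP}$.}
\KwOut{a partition of $V$ into $k$ parts of size $n/k$.}
For all $u$ and $i$, compute $\bz_u^i$ and $p_u^i=(1-\kappa)/k+\kappa x_u^i$.\;
Sample independent standard Gaussian vectors $\bg_1,\dots,\bg_k$.\;
Put each $u$ in the part $C_i$ that minimizes $-\ln\Phi(\bg_i\cdot\bz_u^i)/p_u^i$.\;
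From each part larger than $n/k$, remove a uniformly random set of $|C_i|-n/k$ vertices. Use these vertices to fill the smaller parts.\;
\end{algorithm}

\subsection{The Analysis}

Consider an edge $uv$, with marginals $x=x_u$ and $x'=x_v$ and clock rates $p=p_u$ and $q=p_v$. We write $\xi_i,\eps_i,A_i,\dots$ for the functions above evaluated at $kx_i$, and add a prime for $kx_i'$. Define
\[
s_i\triangleq\by_u^i\cdot\by_v^i,\qquad s\triangleq\sum_is_i,\qquad R\triangleq k\,x\cdot x'=\avg(\xi\xi'),\qquad H_i\triangleq R\,S_iS_i'+D_iD_i'\,\xi_i\xi_i' .
\]
The edge contributes $1-s$ to the objective, and we call $R$ its \emph{overlap}. The correlations $\rho_i=\bz_u^i\cdot\bz_v^i$ are
\begin{equation}\label{eq:rho}
\rho_i=\rho_i^0+\frac{\sigma\,(ks\,S_iS_i'+k^2s_i\,D_iD_i')}{A_iA_i'},\qquad\text{where}\quad\rho_i^0\triangleq-\frac{\sigma H_i}{A_iA_i'} .
\end{equation}
Since $\kappa\xi\le P$, we have
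\begin{equation}\label{eq:rho0}
\sigma R\,\omega_i\omega_i'\le-\rho_i^0\le\sigma R+O(k^{-1/2}).
\end{equation}
The vector $\rho^0$ depends only on $x$ and $x'$. The following inequality is the heart of the analysis.

\begin{proposition}\label{prop:main}
For all probability vectors $x,x'$ with $x\cdot x'\le3/4$, we have $\Col(p,q,\rho^0)\le(1-\kappa^2)/k=1-\alpha_k$.
\end{proposition}

\begin{lemma}\label{lem:edge}
Step~3 of Algorithm~\ref{alg:main} separates $u$ and $v$ with probability at least $\alpha_k(1-s)$.
\end{lemma}

\begin{proof}
The probability in question is $1-\Col(p,q,\rho)$. Since $0\le s_i\le\min\{x_i,x_i'\}$, we have $x\cdot x'\ge s^2/k$. So the shared blocks contribute to $\rho_i$ at most
\[
\omega_i\omega_i'\,\sigma(ks-s^2)\le\omega_i\omega_i'\big(1-(1-\sigma)(1-s)\big).
\]
The own blocks contribute at most $\sqrt{(1-\omega_i^2)(1-\omega_i'^2)}\le1-\omega_i\omega_i'$. Hence $\rho_i\le\rho^*\triangleq1-0.48(1-s)$.

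Suppose $s\ge1/2$. By monotonicity and hypercontractivity,
\[
\Col(p,q,\rho)\le\sum_i(p_iq_i)^{1/(1+\rho^*)}\le(2\kappa)^{0.24(1-s)}\sum_i\sqrt{p_iq_i}\le e^{-2(1-s)}\le s,
\]
which is enough.

Suppose $s<1/2$. Cauchy--Schwarz for the centered vectors gives
\[
x\cdot x'-s\le\sqrt{(1-\|x\|^2)(1-\|x'\|^2)}\le1-x\cdot x',
\]
so $x\cdot x'\le3/4$. Therefore $-0.8\le\rho_i^0\le\rho_i\le0.8$. By \eqref{eq:rho} and Lemma~\ref{lem:mono},
\[
\Col(p,q,\rho)-\Col(p,q,\rho^0)\le\sum_iO\Big(s+\frac{\kappa k\,s_i}{P_iP_i'}\Big)(p_iq_i)^{0.55}=O(\kappa^{0.1}+\kappa k^{-0.1})\,s\le\alpha_ks .
\]
Proposition~\ref{prop:main} now gives $\Col(p,q,\rho)\le1-\alpha_k(1-s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:main} on the solution from Lemma~\ref{lem:RT}. By Lemma~\ref{lem:edge}, the partition after Step~3 has expected value at least $\alpha_k(\OPT-\eta)$. Also $\EE|C_i|=\sum_up_u^i=n/k$.

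For $u\ne v$, the Hermite expansion bounds the covariance of the events $u\in C_i$ and $v\in C_i$ by $\max_j|\bz_u^j\cdot\bz_v^j|$. By \eqref{eq:vector}, this is at most $K\sum_j|\tilde\by_u^j\cdot\tilde\by_v^j|$, where $K$ depends only on $k$. So \eqref{eq:pinsker} gives $\operatorname{Var}(|C_i|/n)\le1/n+K\sqrt{2\eta}$.

Given the partition, Step~4 moves each vertex with probability at most $k\sum_i\big||C_i|/n-1/k\big|$. A cut edge is lost only if one of its endpoints moves. The expected loss is therefore at most $2k^2(1/n+K\sqrt{2\eta})^{1/2}$. Since $\OPT\ge1/2$, the theorem follows by taking $\eta$ small in terms of $k$ and $\delta$, and solving instances of bounded size by enumeration.
\end{proof}

\section{Bounding the Collision Probability}\label{sec:ineq}

We now prove Proposition~\ref{prop:main}. Write $\Col$ for $\Col(p,q,\rho^0)$ and let $\beta\triangleq\min_ir_ir_i'$. From $\avg\xi=\avg\xi'=1$, $\xi_i,\xi_i'\le k$, and $\xi_i\xi_i'\le kR$ we get
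\begin{equation}\label{eq:basic}
\begin{gathered}
\avg\eps=\avg\eps'=0,\qquad\avg|\eps|,\ \avg|\eps'|\le2\kappa,\\
\avg(PP')-1=\avg(\eps\eps')=\kappa^2(R-1),\qquad p_iq_i\le\frac{\kappa^2R+3\kappa}k .
\end{gathered}
\end{equation}

\subsection{Large Overlap}

Assume $R\ge k^{4/5}$, and let $a\triangleq\kappa_0^2R\ge k^{-1/5}$. By \eqref{eq:rho0}, $\rho_i^0\le-a\omega_i\omega_i'/t^2$.

If $a\ge100$, let $\hat a=\min\{a,\sqrt L\}$ and raise every correlation to $-0.49\hat a/t^2$. Lemmas~\ref{lem:mono} and~\ref{lem:product} give $k\Col\le(1+2a)e^{-\hat a/5}$. As $a=O(L)$, this is at most $1/2$, which suffices.

If $a<100$, raise $\rho_i^0$ to $-a\omega_i\omega_i'/t^2$. The same lemmas give
\[
k\Col\le\avg\big(PP'e^{-a\,rr'\omega\omega'}\big)+O(a^2/L).
\]
By Lemma~\ref{lem:param}, $PP'(1-\omega\omega')=O(|\eps|+|\eps'|+\kappa)$, so deleting $\omega\omega'$ from the exponent costs $O(\kappa)$. Next, $PP'\le1+\kappa\xi+\kappa\xi'+\kappa^2\xi\xi'$ and $\avg|rr'-1|=O(\kappa)$. Hence
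\begin{equation}\label{eq:large}
k\Col\le e^{-a}+a\,e^{-\beta a}+O(a^2/L+\kappa).
\end{equation}
We compare this with
\begin{equation}\label{eq:sinh}
e^{-a}+a\,e^{-a/2}=1-e^{-a/2}\big(2\sinh(a/2)-a\big)\le1-e^{-a/2}a^3/24 .
\end{equation}

If $a\ge L^{-3/4}$, use $\beta\ge\frac12-O(\frac{\ln L}L)$. Then $k\Col\le1-\Omega(a^3)+O(a^2\frac{\ln L}L+\kappa)\le1-\kappa^2$.

If $a<L^{-3/4}$, then \eqref{eq:basic} gives $p_iq_i\le2L^{-3/4}/k$. By \eqref{eq:max},
\[
m(p_i)^2+m(q_i)^2\ge2L-\tfrac12\ln L-O(1).
\]
Each summand is at least $L-3\ln L$, because $p_i,q_i\le2\kappa$. It follows that $m(p_i)m(q_i)\ge L-\frac14\ln L-O(1)$, whereas $t^2/2=L-\frac12\ln L+O(1)$. Thus $\beta\ge\frac12+\frac{\ln L}{9L}$. Now \eqref{eq:large}, \eqref{eq:sinh}, and $a^2\ge k^{-2/5}$ give
\[
k\Col\le1-\Omega\Big(a^2\frac{\ln L}L\Big)+O\Big(\frac{a^2}L+\kappa\Big)\le1-\kappa^2 .
\]

\subsection{Small Overlap}

From now on $R<k^{4/5}$. If $R=0$, then $\rho^0=0$ and the proposition holds with equality, so assume $R>0$. Let $e_i\triangleq0.99\,r_i|\eps_i|$, define $e_i'$ similarly, and put
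\[
N\triangleq\avg\Big(\sqrt{(1+e^2)(1+e'^2)}-1\Big),\qquad B\triangleq\avg\big(\xi\xi'(b+b')\big).
\]
By Lemma~\ref{lem:param}, $\avg(SS')\ge(1-\lambda)(1+N)$. Also $DD'\ge\lambda+\kappa(b+b')/2000$. This yields the gain promised in the introduction:
\begin{equation}\label{eq:gain}
\avg H\ge R+0.99\,RN+\frac{\kappa B}{2000}.
\end{equation}

By \eqref{eq:basic}, $p_iq_i=\tO(k^{-6/5})$, so $r_i^2+r_i'^2\ge\frac65-o(1)$. Both squares are at least $\frac12-o(1)$, and hence $\beta\ge\sqrt{0.35}-o(1)\ge0.59$. Since $\sqrt{(1+e_i^2)(1+e_i'^2)}\ge1+e_ie_i'$, we obtain
\begin{equation}\label{eq:N}
N\ge0.57\avg|\eps\eps'|\ge0.57\,\kappa^2|R-1| .
\end{equation}

We have $-\rho_i^0m(p_i)m(q_i)=\kappa_0^2H_i/(P_iP_i')$, which is $o(1)$ by \eqref{eq:rho0}. The error $O(L(\rho_i^0)^2)$ in Lemma~\ref{lem:product} is $O(1/L)$ times the square of this quantity. Expanding the exponential gives
\begin{equation}\label{eq:second}
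k\Col\le1-\kappa^2+\kappa^2R-\kappa_0^2\Big(\avg H-0.51\,\kappa_0^2\avg\frac{H^2}{PP'}\Big).
\end{equation}
To bound the last term, use $H^2\le1.02(RSS')^2+51(DD'\xi\xi')^2$. We have $S\le(1+o(1))P$ and $\avg(PP')=1+o(1)$. We also have $\kappa\xi/P\le2b+3\kappa$ and $\kappa\xi'/P'\le1$. Therefore
\[
0.51\,\kappa_0^2\avg\frac{H^2}{PP'}\le0.53\,\kappa^2R^2+O(\kappa^2B+\kappa^3R).
\]
By Lemma~\ref{lem:weights}, it suffices that the bracket in \eqref{eq:second} is at least $R(1+2/k)$. Since $1/k=o(\kappa^2)$, this follows from \eqref{eq:gain} whenever
\[
0.99N-0.53\,\kappa^2R+\frac{\kappa B}{3000R}\ge0.01\,\kappa^2 .
\]
By \eqref{eq:N}, this condition holds if $R\le1/2$. It holds if $N\ge10\kappa^2$, because $0.53\kappa^2R\le0.53\kappa^2+0.93N$. If $N<10\kappa^2$, then $R\le19$, and the condition holds if $B\ge10^6\kappa$. We are left with the case
\begin{equation}\label{eq:left}
\tfrac12\le R\le19,\qquad N\le10\kappa^2,\qquad B\le10^6\kappa .
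\end{equation}

\subsection{Nearly Uniform Marginals}

The region \eqref{eq:left} contains the uniform point, where the proposition is an equality, so Lemma~\ref{lem:product} is too weak there. We work instead with the exact remainder
\[
\Rem(p,q,\rho)\triangleq\Col(p,q,\rho)-p\cdot q-(1+\sigma)\sum_i\rho_i\,h(p_i)h(q_i).
\]
For uniform $p,q$ and $\rho=\bar\rho\one$ it equals $\Rem_0(\bar\rho)\triangleq\sum_{d\ge2}W_d\bar\rho^{\,d}$.

\begin{lemma}\label{lem:stable}
Let $\eps,\eps'\in[-\frac12,\infty)^k$ have coordinate sum zero, and suppose $Q\triangleq\|\eps\|^2+\|\eps'\|^2\le L^4$. Let $|\bar\rho|\le20\sigma$, and let $\Delta\in\RR^k$ satisfy $\|\Delta\|_\infty\le k^{-0.66}\sqrt Q$ and $\|\Delta\|_1\le k^{-0.49}\sqrt Q$. Then
\[
\Big|\Rem\Big(\frac{\one+\eps}k,\frac{\one+\eps'}k,\bar\rho\one+\Delta\Big)-\Rem_0(\bar\rho)\Big|\le k^{-3.02}Q+\tO(k^{-3})\Big|\sum_i\Delta_i\Big| .
\]
\end{lemma}

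We apply the lemma with $\bar\rho=-\sigma R$ and $\Delta_i=\rho_i^0+\sigma R$, and first check its hypotheses. By the definition of $N$,
\[
\sum_i\min\{\eps_i^2,|\eps_i|\}=O(kN)=O(L),
\]
and likewise for $\eps'$. Hence $|\eps_i|,|\eps_i'|=O(L)$ and
\begin{equation}\label{eq:Q}
Q=O(LkN)=O(L^2).
\end{equation}
If $\xi_i\xi_i'\ge4$, then $b_i+b_i'\ge\min\{\kappa\sqrt{\xi_i\xi_i'}/2,1\}$. Since $\xi_i\xi_i'(b_i+b_i')\le kB=O(\kappa k)$, we get $\xi_i\xi_i'=O(k^{2/3})$ for every $i$. As $\xi_i,\xi_i'=\tO(k^{1/2})$, this gives $|\eps_i\eps_i'|=O(\kappa^2k^{2/3})$. Together with $|\eps_i\eps_i'|\le Q$, we obtain
\begin{equation}\label{eq:prod}
|\eps_i\eps_i'|=O(\kappa k^{1/3}\sqrt Q).
\end{equation}

Let $J\triangleq D\xi/(\sqrt\lambda A)$, so that $-\Delta_i/\sigma=R(\omega_i\omega_i'-1)+\lambda J_iJ_i'$. We have
\[
A^{-1}=1-\dot A\eps+O(\eps^2),\qquad D^2\xi^\sharp=\lambda+2\dot A\eps+O(\eps^2),\qquad b\le\min\{|\eps|,\eps^2/\kappa\}.
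\]
Hence there are $c_1,c_2=O(1)$, depending only on $k$, with
\begin{align*}
\omega&=\sqrt{1-\lambda}+c_1\eps+O(\eps^2),&\omega&=\sqrt{1-\lambda}+O(|\eps|),\\
J&=1+c_2\eps/\kappa+O(\eps^2/\kappa),&J&=1+O(|\eps|/\kappa).
\end{align*}
(For $\eps\ge1$ these follow from $\omega\le1$ and $J=O(1/\kappa)$.) Put $d_i=|\eps_i|+|\eps_i'|$. For some $c_3$ that does not depend on $i$, we get the two estimates
\begin{align*}
-\Delta_i/\sigma&=\lambda(1-R)+c_3(\eps_i+\eps_i')+O(d_i^2/\kappa),\\
-\Delta_i/\sigma&=\lambda(1-R)+O(d_i+|\eps_i\eps_i'|/\kappa).
\end{align*}
By \eqref{eq:basic}, $|\lambda(1-R)|=O(Q/(\kappa k))$. Summing the first estimate cancels the linear terms and gives $|\sum_i\Delta_i|=O(k^{-1/2}Q)$. The second estimate, with \eqref{eq:Q} and \eqref{eq:prod}, gives $\|\Delta\|_1=\tO(k^{-1/2})\sqrt Q$ and $\|\Delta\|_\infty=\tO(k^{-2/3})\sqrt Q$.

Thus Lemma~\ref{lem:stable} applies. Since $(1+\sigma)\sum_i\rho_i^0h(p_i)h(q_i)=-\sigma W_1\avg H$, it gives
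\[
\Col\le p\cdot q-\sigma W_1\avg H+\Rem_0(-\sigma R)+2k^{-3.02}Q .
\]
On the other hand, by \eqref{eq:basic} and the definition of $\kappa$,
\[
\frac{1-\kappa^2}k=p\cdot q-\frac{\kappa^2R}k=p\cdot q-\sigma W_1R+R\Rem_0(-\sigma).
\]
Lemma~\ref{lem:weights} gives $\sigma W_1=(1+o(1))\kappa^2/k$. Together with \eqref{eq:N}, it also gives
\begin{align*}
\Rem_0(-\sigma R)-R\Rem_0(-\sigma)&=R\sum_{d\ge2}W_d(-\sigma)^d(R^{d-1}-1)\\
&\le\Big(\frac12+o(1)\Big)\frac{\kappa^4}kR\,|R-1|\le0.88\,\frac{\kappa^2RN}k .
\end{align*}
Subtracting, and using \eqref{eq:gain} and \eqref{eq:Q}, we conclude that
\[
\Col-\frac{1-\kappa^2}k\le-0.1\,\frac{\kappa^2RN}k+O(Lk^{-2.02}N)\le0,
\]
because $R\ge1/2$ and $\kappa^2/k=\Theta(Lk^{-2})$. This completes the proof of Proposition~\ref{prop:main}.\qed

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
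We have $z'(y)=v(z(y))$, where $v=\Phi\ln\Phi/\phi$. With $g=\phi/\Phi$,
\[
v'=\ln\Phi+1+zv,\qquad(\ln\Phi)'=g,\qquad g'=-zg-g^2 .
\]
So every derivative of $z(y)$ is a polynomial in $z$, $v$, $\ln\Phi$, and $g$, each of which grows at most polynomially in $|z|$. For $z\ge0$ we have $|v|\le(1-\Phi)/\phi\le\min\{2,1/z\}$, so $z'=v$ and $z''=vv'$ are bounded there.

If $T$ is exponential of mean $1$, then $z(\ln T+\ln p)$ is distributed as $M_p$. The $j$th derivative of $m$ with respect to $\ln p$ is therefore $\EE[z^{(j)}(\ln T+\ln p)]$. Every fixed moment of $|M_p|$ is $\tO(1)$. Every fixed moment of its negative part is $O(1)$, since $M_p$ stochastically dominates a standard Gaussian. Both claims follow.
\end{proof}

\section{Missing Proofs from Section~\ref{sec:alg}}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Condition on the pairs $(Z_j,Z_j')$ with $j\ne i$. Let $U=\min_{j\ne i}T_j/p_j$, which is exponential of rate $1-p_i$. Then $I_p=i$ exactly when $Z_i>\theta\triangleq\Phi^{-1}(e^{-p_iU})$. Let $X$ be the indicator of this event, and define $\theta'$ and $X'$ similarly. Let $\chi$ indicate that the two races among the parts $j\ne i$ have the same winner. The indicator of a collision is $XX'+\chi(1-X)(1-X')$. By Plackett's identity $\frac{\partial}{\partial\rho_i}\EE[XX']=\phi_{\rho_i}(\theta,\theta')$, and so
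\[
\frac{\partial\Col}{\partial\rho_i}=\EE\big[(1+\chi)\,\phi_{\rho_i}(\theta,\theta')\big]\ge0 .
\]
For $|\rho_i|\le0.8$ we have $\phi_{\rho_i}(\theta,\theta')=O(e^{-(\theta^2+\theta'^2)/3.6})$. Moreover,
\[
e^{-\theta^2/1.8}=O\big((1-\Phi(\theta))^{1.1}\big)=O\big((p_iU)^{1.1}\big).
\]
Cauchy--Schwarz gives the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Condition on $(Z_i,Z_i')$. Both races are won by $i$ exactly when, for each $j\ne i$, the variables $Z_j$ and $Z_j'$ lie below certain thresholds. As $\rho_j\le0$, these two events are negatively correlated. Hence
\[
\Pr[I_p=I_q=i]\le\EE\big[\Phi(Z_i)^{1/p_i-1}\Phi(Z_i')^{1/q_i-1}\big]=p_iq_i\,\EE\left[\frac{\phi_{\rho_i}(M,M')}{\phi(M)\phi(M')}\right],
\]
where $M$ and $M'$ are independent copies of $M_{p_i}$ and $M_{q_i}$. Denote their means by $m$ and $m'$; both are $O(\sqrt L)$. With $\varrho=\rho_i/(1-\rho_i^2)$, the ratio of densities is at most $(1-\rho_i^2)^{-1/2}e^{\varrho MM'}$. Put $X=M'-m'$. The subgaussian bound for $M$, followed by Cauchy--Schwarz, gives
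\[
\EE[e^{\varrho MM'}]\le\EE\big[e^{\varrho mM'+\varrho^2M'^2/2}\big]\le e^{\varrho mm'+\varrho^2m'^2}\,\EE[e^{2\varrho mX}]^{1/2}\,\EE[e^{2\varrho^2X^2}]^{1/2}.
\]
Since $X$ is subgaussian, the last two expectations are at most $e^{2\varrho^2m^2}$ and $(1-4\varrho^2)^{-1/2}$. The lemma follows from $\varrho mm'\le\rho_imm'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
By \eqref{eq:hyper}, $\sum_dL^{-d}W_d=O(1/k)$, which is the first claim. For $\rho=-k^{-1/2}$ it follows that $kc(\rho)=1+t^2\rho+kW_2\rho^2+\tO(k^{-3/2})$. Lemma~\ref{lem:product} gives
\[
kc(\rho)\le1+t^2\rho+\big(t^4/2+O(L)\big)\rho^2+\tO(k^{-3/2}).
\]
Hence $kW_2\le t^4/2+O(L)$. Finally,
\[
1-kc(-\sigma)=(1+\sigma)\kappa_0^2-kW_2\sigma^2+\tO(k^{-3}),
\]
and $0\le kW_2\sigma^2=O(L^2/k^2)$ gives both bounds on $\kappa^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:param}]
As a function of $\eps\ge-\kappa$, $r$ is decreasing and $r(0)=1$. By Lemma~\ref{lem:max}, its first two derivatives are $O(1/(tP))$ and $O(1/(tP^2))$. Together with \eqref{eq:max} and $P/k\le2\kappa$, this proves Item~1 and $\dot A=1+O(1/t)$.

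The second derivative of $A^2=P^2r^2$ is $2r^2+O(1/t)$. By Taylor's theorem and the monotonicity of $r$,
\[
A^2\ge1+2\dot A\eps+(r^2-o(1))\eps^2,\qquad\text{that is,}\qquad A^2-\lambda\xi^\sharp\ge1-\lambda+(r^2-o(1))\eps^2 .
\]
If $b\ne0$, then $\xi^\sharp\le\xi\le2\eps/\kappa$, so $\lambda b\,\xi^\sharp\le(4+o(1))\eps^2\le9r^2\eps^2$. Subtracting $\lambda b\,\xi^\sharp/1000$ proves Item~2.

Finally, $0<\kappa\xi^\sharp\le\eps+2\kappa$, so
\[
0\le1-\omega^2=\frac{D^2\xi^\sharp}{A^2}\le\frac{2.01(\eps+2\kappa)}{r^2P^2}.
\]
For $\eps\le10$ we have $r=1-o(1)$ and $(\eps+2\kappa)/P^2\le\frac14+o(1)$. For $\eps>10$ we have $r^2\ge0.49$ and $(\eps+2\kappa)/P^2\le0.1$. In both cases $1-\omega^2\le0.51$, and Item~3 follows.
\end{proof}

\section{Missing Proofs from Section~\ref{sec:ineq}}

We first show that $\Col$ is smooth, with bounds that do not depend on $k$.

\begin{lemma}\label{lem:smooth}
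Let $\eps,\eps',\Delta\in\RR^k$ have Euclidean norm at most $1/4$, let $\eps$ and $\eps'$ have coordinate sum zero, and let $|\bar\rho|\le1/4$. On $[0,1]$, the $j$th derivative of
\[
\tau\mapsto\Col\Big(\frac{\one+\tau\eps}k,\frac{\one+\tau\eps'}k,\bar\rho\one+\tau\Delta\Big)
\]
is bounded by a constant depending only on $j$. Its first derivative at $0$ is linear in $(\eps,\eps',\Delta)$.
\end{lemma}

\begin{proof}
In terms of $X_i=\ln T_i-\ln(1+\tau\eps_i)$ and $X_i'=\ln T_i'-\ln(1+\tau\eps_i')$, a collision is an event that does not depend on $\tau$. It is therefore enough to bound the $j$th derivative of their joint density in $L^1$.

The pair $(\ln T_i,\ln T_i')$ has density
\[
\exp\big(y-e^y+y'-e^{y'}\big)\,\frac{\phi_{\rho_i}(z(y),z(y'))}{\phi(z(y))\,\phi(z(y'))}.
\]
Here $e^y=-\ln\Phi(z(y))$ and $|\rho_i|\le1/2$. By Lemma~\ref{lem:max}, every partial derivative of the logarithm of this density in $(y,y',\rho_i)$ is bounded by a polynomial in $|z(y)|$ and $|z(y')|$. Under the density, $z(y)$ and $z(y')$ are standard Gaussians.

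Let $\psi_i$ be the density of $(X_i,X_i')$, and let $d_i=|\eps_i|+|\eps_i'|+|\Delta_i|$. It follows that, for $l\ge1$, the variable $(\partial_\tau^l\psi_i)/\psi_i$ has $L^2(\psi_i)$ norm $O_l(d_i)$, uniformly in $\tau$. These bounds justify differentiating under the integral sign. In particular, each such variable has mean zero, and the first derivative at $0$ is linear in the direction.

By Leibniz's rule, $(\partial_\tau^j\prod_i\psi_i)/\prod_i\psi_i=\sum_\Gamma\Psi_\Gamma$. The sum is over non-empty sets $\Gamma\subseteq[k]$ of size at most $j$, and $\Psi_\Gamma$ collects the terms in which exactly the factors in $\Gamma$ are differentiated. By independence the $\Psi_\Gamma$ are orthogonal, and $\|\Psi_\Gamma\|_2=O_j(\prod_{i\in\Gamma}d_i)$. So the squared $L^2$ norm of the sum is $O_j(\prod_i(1+d_i^2))=O_j(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Let $p=(\one+\eps)/k$, $q=(\one+\eps')/k$, and $\rho=\bar\rho\one+\Delta$. All $p_i$ and $q_i$ are $\tO(1/k)$. We first prove the weaker estimate
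\begin{equation}\label{eq:osc}
|\Rem(p,q,\rho)-\Rem_0(\bar\rho)|\le k^{-3.1}.
\end{equation}

\emph{Degree one.} The bracket in \eqref{eq:level1} is $1+\sigma+\tO(k^{-2})$, and $\sum_i|\rho_i|h(p_i)h(q_i)=\tO(k^{-2})$. So $\Rem(p,q,\rho)$ equals the part of \eqref{eq:hermite} with $|\nu|\ge2$, up to an error $\tO(k^{-4})$.

\emph{Replacing $\rho$ by $\bar\rho\one$.} Let $\rho_{\max}=|\bar\rho|+\|\Delta\|_\infty=\tO(k^{-0.66})$. For $|\nu|\ge2$,
\[
\big|\rho^\nu-\bar\rho^{\,|\nu|}\big|\le\sum_i\nu_i|\Delta_i|\,\rho_{\max}^{|\nu|-1}\le2L^2\rho_{\max}\,L^{-|\nu|}\sum_{i:\nu_i\ge1}|\Delta_i| .
\]
Let $\EE_i$ denote averaging over $Z_i$. By Cauchy--Schwarz, the replacement costs at most
\[
2L^2\rho_{\max}\sum_i|\Delta_i|\,\|f_p-\EE_if_p\|_*\,\|f_q-\EE_if_q\|_* .
\]
Coordinate $i$ of $f_p-\EE_if_p$ has $L^1$ norm at most $2p_i$. Resampling $Z_i$ changes a coordinate $j\ne i$ of $f_p$ only if $j$ wins among the parts other than $i$, and $i$ wins in one of the two runs. The winner of a race of exponentials is independent of the winning time, so this has probability at most $2p_ip_j/(1-p_i)$. By \eqref{eq:hyper}, $\|f_p-\EE_if_p\|_*=\tO(1/k)$, and likewise for $q$. The cost is thus $\tO(k^{-0.66-0.49-2})=\tO(k^{-3.15})$.

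\emph{Replacing $p$ and $q$ by the uniform vector.} Let $f=f_{\one/k}$ and $P_i=1+\eps_i$. On the same input, $f_p$ and $f$ both select $i$ with probability
\[
\Big(\sum_j\max\{P_j/P_i,1\}\Big)^{-1}\ge\frac{\min\{P_i,1\}}{k(1+\avg|\eps|)} .
\]
So coordinate $i$ of $f_p-f$ has $L^1$ norm at most $(|\eps_i|+2\avg|\eps|)/k$. By \eqref{eq:hyper}, $\|f_p-f\|_*$ and $\|f_q-f\|_*$ are $\tO(1/k)$, while $\|f\|_*$ and $\|f_q\|_*$ are $\tO(k^{-1/2})$. This replacement costs at most
\[
(L\bar\rho)^2\big(\|f_p-f\|_*\|f_q\|_*+\|f\|_*\|f_q-f\|_*\big)=\tO(k^{-3.5}).
\]
What remains is $\Rem_0(\bar\rho)$, so \eqref{eq:osc} holds.

\emph{Interpolation.} If $Q\ge1/16$, the lemma follows from \eqref{eq:osc}, and if $Q=0$ it is trivial. Otherwise let $\tau_0=4\sqrt Q<1$. For $\tau\in[0,1]$, let $F(\tau)$ be the difference $\Rem-\Rem_0(\bar\rho)$ when $(\eps,\eps',\Delta)$ is scaled by $\tau/\tau_0$. The scaled vectors satisfy the hypotheses of the lemma, so $|F|\le k^{-3.1}$ on $[0,1]$.

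We claim that $F^{(100)}=O(1)$. For the term $\Col$ this is Lemma~\ref{lem:smooth}. The term $p\cdot q$ is quadratic in $\tau$. By Lemma~\ref{lem:max}, each fixed derivative of $h(p_i)$ or $h(q_i)$ is $\tO(1/k)$, which handles the last term of $\Rem$.

The Landau--Kolmogorov inequality on an interval \cite[Chapter~2]{DL93} states that
\[
\|F''\|_\infty=O_j\big(\|F\|_\infty+\|F\|_\infty^{1-2/j}\,\|F^{(j)}\|_\infty^{2/j}\big).
\]
With $j=100$ it gives $\|F''\|_\infty=O(k^{-3.03})$.

Finally, $F'(0)$ is linear in $(\eps,\eps',\Delta)$ and is invariant under permuting the parts. Averaging over all permutations replaces this direction by $(0,0,(\avg\Delta)\one)$. Thus $\tau_0F'(0)=\Rem_0'(\bar\rho)\avg\Delta$, and $\Rem_0'(\bar\rho)=\tO(k^{-2})$ by Lemma~\ref{lem:weights}. Since $F(0)=0$, Taylor's theorem gives
\[
|F(\tau_0)|\le\tO(k^{-3})\Big|\sum_i\Delta_i\Big|+O(k^{-3.03}Q),
\]
as required.
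\end{proof}

\end{document}
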